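# Sharp bounds for Riesz means of order one half on domains under a graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berezin–Li–Yau inequality bounds Riesz means of Dirichlet eigenvalues by their Weyl term when the order is at least one. We prove this bound for all orders $\gamma\ge 1/2$, in every dimension, on open sets lying between a hyperplane and a graph. No convexity or regularity is assumed, and the base may be any open set. In particular, Pólya's conjecture holds for all prisms over such sets. The method also applies to hyperbolic space and to a constant magnetic field in three dimensions. In the magnetic case the exponent $1/2$ is optimal.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be an open set of finite volume, and let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of the Dirichlet Laplacian in $\Omega$. We study the inequality

$$
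\sum_j(\lambda-\lambda_j)_+^\gamma\le L_{\gamma,d}\,|\Omega|\,\lambda^{\gamma+d/2},\qquad \lambda>0, \tag{1.1}
$$

where

$$
L_{\gamma,d}=\frac1{(2\pi)^d}\int_{\mathbb R^d}(1-|\xi|^2)_+^\gamma\,d\xi=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)}.
$$

By Weyl's law the constant cannot be lowered. For $\gamma=0$ the left hand side counts the eigenvalues below $\lambda$, and (1.1) is Pólya's conjecture, which he proved for tiling domains [Pó]. For $\gamma\ge1$ the inequality holds for all $\Omega$ by the work of Berezin [Be] and Li and Yau [LY]. Those results depend on the convexity of $s\mapsto(\lambda-s)_+^\gamma$, which is lost when $\gamma<1$.

It is an open problem how far below one the exponent can be taken. Frank and Larson proved that (1.1) holds on convex sets for some $\gamma<1$ depending on the dimension; see [FL, Theorem 2.1]. The value $\gamma=1/2$ is of special interest. Inequality (1.1) with this exponent is equivalent to Pólya's conjecture for all the cylinders $\Omega\times(0,\ell)$, $\ell>0$.

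Write points of $\mathbb R^d$ as $(x,t)$ with $x\in\mathbb R^{d-1}$ and $t\in\mathbb R$. We call an open set $\Omega\subset\mathbb R^{d-1}\times(0,\infty)$ a *subgraph* if

$$
(x,t)\in\Omega,\quad 0<s<t\quad\Longrightarrow\quad (x,s)\in\Omega .
$$

Equivalently, $\Omega=\{(x,t)\,;\ x\in\omega,\ 0<t<g(x)\}$, where $\omega\subset\mathbb R^{d-1}$ is open and $g:\omega\to(0,\infty]$ is lower semicontinuous. The base $\omega$ may have any topology, and $g$ may oscillate on all scales.

**Theorem 1.1.** *Let $d\ge 2$ and let $\Omega\subset\mathbb R^d$ be a subgraph of finite volume. Then (1.1) holds for every $\gamma\ge1/2$.*

This gives Pólya's inequality for prisms over subgraphs. The ends of the prism may be oblique or curved.

**Theorem 1.2.** *Let $\Omega\subset\mathbb R^d$ be a subgraph of finite volume, let $h:\Omega\to\mathbb R$ be continuous, and let $\ell>0$. Put*

$$
D=\{(z,y)\in\Omega\times\mathbb R\,;\ h(z)<y<h(z)+\ell\}.
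$$

*Then the Dirichlet eigenvalues of $D$ satisfy*

$$
\lambda_j(D)\ge\Big(\frac{j}{L_{0,d+1}\,|D|}\Big)^{2/(d+1)},\qquad j\ge1 .
$$

Here is an outline of the proof of Theorem 1.1. We replace $\lambda+\Delta_x$ by its positive part and discretize in $x$. This produces a system of ordinary differential equations with a nonnegative matrix potential $V$. As one moves from the graph towards the base, new components enter the system with Dirichlet data, and no component leaves. We continue the system beyond the base with zero potential. Its negative eigenvalues $-\kappa^2$ then give zeros $i\kappa$ of an entire function $F(k)$.

For real $k$, the quantity $|u'|^2+k^2|u|^2+\langle Vu,u\rangle$ can increase only by the squared initial slopes of the entering components. This forces $|F|\le1$ on the real axis. The maximum principle, applied after dividing out the zeros, gives $\sum\kappa\le\frac14\int\operatorname{tr}V$. Since $\frac14=L_{1/2,1}$, this is the semiclassical bound.

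The argument uses very little about the operator in the $x$ variables. For $B>0$ consider

$$
H_B=(-i\nabla_x-A(x))^2-\partial_t^2,\qquad A(x)=\tfrac B2(-x_2,x_1),
$$

which describes a constant magnetic field in $\mathbb R^3$ perpendicular to the base. For this operator we can determine the admissible exponents exactly.

**Theorem 1.3.** *Let $B>0$ and $\gamma\ge0$. The Dirichlet eigenvalues of $H_B$ satisfy (1.1) on every subgraph $\Omega\subset\mathbb R^3$ of finite volume if and only if $\gamma\ge1/2$.*

In hyperbolic space $\mathbb H^d$ of curvature $-1$, the base can be replaced by a point at infinity. The next theorem applies, for instance, to every convex polyhedron of finite volume with an ideal vertex.

**Theorem 1.4.** *Let $\Omega\subset\mathbb H^d$, $d\ge2$, be an open set of finite volume. Suppose that there is an ideal point $p$ such that the geodesic ray from any point of $\Omega$ to $p$ lies in $\Omega$. Then for $\gamma\ge1/2$ and $\lambda>0$,*

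$$
\sum_j\Big(\lambda+\frac{(d-1)^2}4-\lambda_j\Big)_+^\gamma\le L_{\gamma,d}\operatorname{vol}(\Omega)\,\lambda^{\gamma+d/2}.
$$

We now discuss related work. Laptev [La] proved Pólya's inequality for a product when one factor has dimension at least two and itself satisfies Pólya's inequality. Theorem 1.2 requires no such information on $\Omega$. Other known cases include balls [FLPS] and sufficiently thin products [HW]. For arbitrary bounded planar open sets, Speciel [Sp] recently obtained Pólya's bound for $\lambda_j$ up to the factor $2/3$. For constant magnetic fields, (1.1) with $\gamma\ge1$ is due to Erdős, Loss and Vougalter [ELV], and Frank, Loss and Weidl [FLW] showed that it fails in the plane for $\gamma<1$. Lieb–Thirring inequalities in $\mathbb H^d$ and their consequences for domains are studied in [ILW].

Several ingredients of the proof are classical. The reduction to matrix potentials on a line is the strategy of Laptev and Weidl [LW], who obtained semiclassical constants for $\gamma\ge3/2$. Reading eigenvalue sums from the expansion of a Jost function goes back to Zakharov and Faddeev [ZF]. The monotone quantity is a matrix version of the one in the Sonin–Pólya theorem, and it can also be viewed as a Rellich identity.

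For general potentials on the whole line, the trace formula of order $1/2$ gives a *lower* bound with constant $1/4$ [Sc], while the best upper bound has constant $1/2$ [HLT, HLW]. The point of the present argument is that monotonicity and the Dirichlet condition reverse the sign in this trace formula, as happens for the focusing Zakharov–Shabat system [ZS]. Bounds for the number of eigenvalues of monotone potentials, with constants larger than the semiclassical one, appear in [Ca, LRS].

These results do not settle (1.1) with $\gamma=1/2$ for arbitrary open sets. The proof needs all components of the system to enter from the same side. In particular, it does not cover the region between two general graphs.

Section 2 contains the estimate for systems of ordinary differential equations. Section 3 extends it to operator valued potentials. Theorems 1.1–1.4 are proved in Section 4.

## 2. Upper bound for systems with monotone potentials

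Fix real numbers $a_1\le\cdots\le a_n<b$. Let $V$ be a step function on $[a_1,\infty)$ with finitely many steps, whose values are Hermitian $n\times n$ matrices. Assume that

$$
V(s)\ge V(t)\ge0\quad\text{for } s\le t,\qquad V(t)=0\quad\text{for } t\ge b. \tag{2.1}
$$

Let $H$ be the self-adjoint operator in $\bigoplus_jL^2(a_j,\infty)$ with quadratic form

$$
\int\big(|u'|^2-\langle Vu,u\rangle\big)\,dt,\qquad u\in\bigoplus_{j=1}^nH_0^1(a_j,\infty).
$$

Each component $u_j$ is extended by zero to $t<a_j$. Since $V$ is bounded and compactly supported, the negative spectrum of $H$ is discrete. We list it with multiplicity as $-\kappa_1^2\le-\kappa_2^2\le\cdots$, where $\kappa_m>0$.

**Proposition 2.1.** *Under assumption (2.1),*

$$
\sum_m\kappa_m\le\frac T4,\qquad\text{where } T=\sum_{j=1}^n\int_{a_j}^bV_{jj}(t)\,dt .
$$

We first construct the function $F$ from the introduction. Given $k\in\mathbb C$ and $c\in\mathbb C^n$, consider the initial value problem

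$$
\begin{cases}
u_j''+k^2u_j+(Vu)_j=0 & \text{for } t>a_j,\\
u_j=0&\text{for } t\le a_j,\\
u_j'(a_j+)=c_j,
\end{cases}
\qquad j=1,\dots,n. \tag{2.2}
$$

Here $u_j$ is continuous on $\mathbb R$ and $C^1$ on $[a_j,\infty)$. Derivatives at the points $a_j$ are taken from the right. Solving successively between the points $a_j$ and the jumps of $V$ shows that there is a unique solution. It is linear in $c$ and entire in $k$.

Let $p(t)$ be the number of indices $j$ with $a_j\le t$. At time $t$, only the first $p(t)$ components of $u$ and $u'$ can be nonzero, and they depend only on $c_1,\dots,c_{p(t)}$. Let $Y(t,k)$ and $Z(t,k)$ be the $p(t)\times p(t)$ matrices that send these data to

$$
u'(t)-iku(t)\qquad\text{and}\qquad u'(t)+iku(t),
$$

respectively. Define the entire function

$$
F(k)=\exp\Big(ik\sum_{j=1}^n(b-a_j)\Big)\det Y(b,k).
$$

**Lemma 2.2.** *The function $F$ has the following properties.*

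(a) *If $\kappa>0$ and $-\kappa^2$ is an eigenvalue of $H$ of multiplicity $r$, then $F$ vanishes at $i\kappa$ to order at least $r$.*

(b) *$|F(k)|\le1$ for $k\in\mathbb R$.*

(c) *As $|k|\to\infty$ with $\operatorname{Im}k\ge0$, one has uniformly*

$$
F(k)=1+\frac{T}{2ik}+O(|k|^{-2}).
$$

*Proof of part (a).* An eigenfunction $u$ solves (2.2) with $k=i\kappa$ and $c_j=u_j'(a_j+)$, and it is determined by $c$. For $t\ge b$ it equals $e^{-\kappa(t-b)}u(b)$. Hence

$$
Y(b,i\kappa)c=u'(b)+\kappa u(b)=0 .
$$

The kernel of $Y(b,i\kappa)$ therefore has dimension at least $r$. In a suitable fixed basis, $r$ columns of $Y(b,k)$ vanish at $k=i\kappa$, which proves the claim.

*Proof of part (b).* Let $k$ be real, let $u$ solve (2.2), and set

$$
e(t)=|u'(t)|^2+k^2|u(t)|^2+\langle V(t)u(t),u(t)\rangle .
$$

We take $e=0$ for $t<a_1$. On an open interval where $p$ and $V$ are constant,

$$
e'=2\operatorname{Re}\langle u''+k^2u+Vu,\,u'\rangle=0 .
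$$

Indeed, the first $p$ components of the left factor vanish by (2.2), and the remaining components of $u'$ vanish.

Consider now the endpoints of these intervals. The function $u$ is continuous, so by (2.1) the term $\langle Vu,u\rangle$ can only jump downwards. The derivative $u_j'$ jumps only at $a_j$, where it goes from $0$ to $c_j$. Adding the jumps gives $e(b-)\le|c|^2$. Since $V\ge0$, it follows that

$$
|u'(b)|^2+k^2|u(b)|^2\le|c|^2. \tag{2.3}
$$

The function $\operatorname{Im}\langle u',u\rangle$ is continuous, because $u_j(a_j)=0$. Away from finitely many points its derivative is

$$
\operatorname{Im}\langle u'',u\rangle=-\operatorname{Im}\langle(k^2+V)u,u\rangle=0.
$$

So it vanishes identically, and the left hand side of (2.3) equals $|u'(b)-iku(b)|^2=|Y(b,k)c|^2$. Thus $Y(b,k)$ is a contraction, and $|F(k)|=|\det Y(b,k)|\le1$.

*Proof of part (c).* Let $k\neq0$ and $\operatorname{Im}k\ge0$. Denote by $V_t$ the upper left $p(t)\times p(t)$ block of $V(t)$. Between the points $a_j$, equation (2.2) reads

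$$
Y'=-ikY+\frac1{2ik}V_t(Y-Z),\qquad Z'=ikZ+\frac1{2ik}V_t(Y-Z). \tag{2.4}
$$

At $t=a_1$ both matrices are the identity. Whenever $p$ increases, they are replaced by $Y\oplus I$ and $Z\oplus I$, where the identity block corresponds to the entering components.

Consider the Riccati equation

$$
S'=2ikS+\frac1{2ik}(I-S)V_t(I-S),\qquad S(a_1)=I,
$$

with the same rule $S\mapsto S\oplus I$ when $p$ increases. Put

$$
S_0(t)=\operatorname{diag}\big(e^{2ik(t-a_j)}\big)_{j\le p(t)},\qquad R=S-S_0 .
$$

When padded with zeros to size $n\times n$, the matrix $R$ is continuous in $t$. It satisfies

$$
R(t)=\frac1{2ik}\int_{a_1}^te^{2ik(t-s)}\,(I-S(s))V_s(I-S(s))\,ds,
$$

where the integrand is padded in the same way. We have $\|S_0\|\le1$ and $|e^{2ik(t-s)}|\le1$. As long as $\|R\|\le1$, it follows that

$$
\|R(t)\|\le\frac{9(b-a_1)\|V(a_1)\|}{2|k|}.
$$

For large $|k|$ this is less than $1$. By continuation, $S$ exists on all of $[a_1,b]$, and $S=S_0+O(|k|^{-1})$ uniformly.

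Let $\widetilde Y$ solve

$$
\widetilde Y'=\Big(-ik+\frac1{2ik}V_t(I-S)\Big)\widetilde Y
$$

with the same initial condition and enlargement rule as $Y$. Differentiating $S\widetilde Y$ shows that the pair $(\widetilde Y,S\widetilde Y)$ solves (2.4), with the same initial conditions and enlargements as $(Y,Z)$. Hence $\widetilde Y=Y$.

The enlargements do not change the determinant, and $\int_{a_1}^bp(t)\,dt=\sum_j(b-a_j)$. Liouville's formula therefore gives

$$
F(k)=\exp\Big(\frac1{2ik}\int_{a_1}^b\operatorname{tr}\big(V_t(I-S)\big)\,dt\Big).
$$

The integral equals

$$
T-\sum_{j=1}^n\int_{a_j}^bV_{jj}(t)e^{2ik(t-a_j)}\,dt+O(|k|^{-1}).
$$

Since $V_{jj}$ is a step function, each integral in the sum is $O(|k|^{-1})$. This proves (c). $\square$

*Proof of Proposition 2.1.* Take any finite number $N$ of the negative eigenvalues, counted with multiplicity, and set

$$
G(k)=F(k)\prod_{m=1}^N\frac{k+i\kappa_m}{k-i\kappa_m}.
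$$

By Lemma 2.2, the function $G$ is entire, $|G|\le1$ on $\mathbb R$, and $G(k)\to1$ as $|k|\to\infty$ in the closed upper half plane. The maximum principle gives $|G|\le1$ in that half plane. On the other hand, as $s\to+\infty$,

$$
G(is)=1+\frac1s\Big(2\sum_{m=1}^N\kappa_m-\frac T2\Big)+O(s^{-2}).
$$

The coefficient of $1/s$ is real, so it must be nonpositive. Thus $\sum_{m\le N}\kappa_m\le T/4$. $\square$

**Remark.** For $n=1$ the proposition says that decreasing step potentials on a half line, with a Dirichlet condition at the endpoint, satisfy the Lieb–Thirring inequality of order $1/2$ with the semiclassical constant. Monotonicity cannot be omitted. For a narrow well far from the endpoint, $\kappa_1$ is close to $\frac12\int V$.

## 3. Upper bound for operator valued potentials

In this section $U\subset\mathbb R^{d-1}\times\mathbb R$ is an open set such that

$$
(x,t)\in U,\quad s>t\quad\Longrightarrow\quad(x,s)\in U. \tag{3.1}
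$$

Let $W(t)$, $t\in\mathbb R$, be bounded self-adjoint operators on $L^2(\mathbb R^{d-1})$, and let $w:\mathbb R\to[0,\infty)$ be nonincreasing. We assume that

$$
W(s)\ge W(t)\ge0\quad\text{for } s\le t,\qquad \langle W(t)f,f\rangle\le w(t)\,\|f\|_{L^1}^2\quad\text{for } f\in L^1\cap L^2. \tag{3.2}
$$

Regarding a function $u(x,t)$ as a function of $t$ with values in $L^2(\mathbb R^{d-1})$, we write

$$
q_\sigma(u)=\int_{\mathbb R}\Big(\|\partial_tu\|^2+\sigma^2\|u\|^2-\langle W(t)u,u\rangle\Big)\,dt .
$$

**Proposition 3.1.** *Assume (3.1) and (3.2), and let $\sigma_1,\dots,\sigma_N>0$. Suppose that for each $m\le N$ there is an $m$-dimensional subspace $E_m\subset C_c^\infty(U)$ on which $q_{\sigma_m}$ is negative definite. Then*

$$
\sum_{m=1}^N\sigma_m\le\frac14\int_Uw(t)\,dx\,dt .
$$

*Proof.* We reduce the claim to Proposition 2.1 in three steps.

*Step 1: Discretization in $x$.*

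Choose a compact set $K\subset U$ containing the supports of all functions in $E_1,\dots,E_N$. Choose $a<b$ with $K\subset\{a<t<b\}$. Divide $\mathbb R^{d-1}$ into closed cubes of side $\delta$, and let $Q_1,\dots,Q_n$ be those that meet the projection of $K$. Put

$$
a_j=\min\{t\,;\ (x,t)\in K\text{ for some }x\in Q_j\},
$$

and number the cubes so that $a_1\le\cdots\le a_n$.

If the diameter of the cubes is less than the distance from $K$ to the complement of $U$, then $Q_j\times\{a_j\}\subset U$. By (3.1),

$$
Q_j\times[a_j,\infty)\subset U. \tag{3.3}
$$

Let $\Pi_\delta$ be the orthogonal projection in $L^2(\mathbb R^{d-1})$ onto the functions that are constant on each cube of the grid. It commutes with $\partial_t$ and converges strongly to the identity as $\delta\to0$. The spaces $E_m$ are finite dimensional, and $\|W(t)\|\le\|W(a)\|$ for $t\ge a$. We can therefore fix $\delta$ so small that (3.3) holds and

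$$
q_{\sigma_m}(\Pi_\delta u)<0\qquad\text{for } u\in E_m\setminus\{0\},\quad m\le N. \tag{3.4}
$$

In particular, $\Pi_\delta$ is injective on each $E_m$.

*Step 2: The matrix problem.*

Let $f_j=|Q_j|^{-1/2}\mathbf 1_{Q_j}$. For $u\in E_m$ we have

$$
\Pi_\delta u=\sum_{j=1}^nu_j(t)f_j,\qquad u_j\in H_0^1(a_j,b).
$$

Let $M(t)$ be the matrix of the form $\langle W(t)\,\cdot\,,\cdot\,\rangle$ in the orthonormal system $f_1,\dots,f_n$. By (3.2), $M(t)$ is nonnegative and nonincreasing, and $M_{jj}(t)\le w(t)|Q_j|$.

Take a partition $a=t_0<\cdots<t_r=b$ with mesh at most $\varepsilon$. Define $V(t)=M(t_i)$ on $[t_i,t_{i+1})$ and $V(t)=0$ for $t\ge b$. Then $V$ satisfies (2.1), and $V\ge M$ on $[a,b)$.

Let $H$ be the corresponding operator from Section 2. By (3.4), the form of $H+\sigma_m^2$ is negative definite on a space of dimension $m$. The min–max principle shows that $H$ has at least $N$ negative eigenvalues, and that $\kappa_m>\sigma_m$ for $m\le N$.

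*Step 3: Estimate of the trace.*

Since $w$ is nonnegative and nonincreasing,

$$
\int_{a_j}^bV_{jj}(t)\,dt\le|Q_j|\Big(\int_{a_j}^bw(t)\,dt+\varepsilon\,w(a)\Big).
$$

The columns in (3.3) have disjoint interiors. Proposition 2.1 therefore gives

$$
\sum_{m=1}^N\sigma_m\le\frac14\int_Uw(t)\,dx\,dt+\frac{\varepsilon\,w(a)}4\sum_{j=1}^n|Q_j| .
$$

Letting $\varepsilon\to0$ completes the proof. $\square$

## 4. Riesz means and Pólya's inequality

In all the settings below, $\lambda_j$ may be defined as the $j$th min–max value of the Rayleigh quotient on $C_c^\infty(\Omega)$. The bounds that we prove show that $\lambda_j\to\infty$, so these numbers are the Dirichlet eigenvalues.

It is enough to prove the upper bounds for $\gamma=1/2$. For $\gamma>1/2$ one has

$$
(\lambda-\mu)_+^\gamma=c_\gamma\int_0^\infty(\lambda-s-\mu)_+^{1/2}\,s^{\gamma-3/2}\,ds
$$

with a constant $c_\gamma>0$. Applying this identity both to the eigenvalues and to $\mu=|\xi|^2$ turns the bound of order $1/2$ into the bound of order $\gamma$. This is the argument of Aizenman and Lieb [AL].

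We will also use the identities

$$
\tfrac14L_{1,d-1}=L_{1/2,d},\qquad \tfrac1\pi L_{1/2,d}=L_{0,d+1},\qquad L_{\gamma,1}L_{\gamma+1/2,2}=L_{\gamma,3}. \tag{4.1}
$$

*Proof of Theorem 1.1.* Let $\Omega^-$ be the reflection of $\Omega$ in $\{t=0\}$, and let $U$ be the union of all its translates by $(0,s)$, $s\ge0$. Then $U$ is open and satisfies (3.1). Since $\Omega$ is a subgraph, $U\cap\{t<0\}=\Omega^-$.

For $t<0$ let $W(t)$ be the Fourier multiplier with symbol $(\lambda-|\xi|^2)_+$, $\xi\in\mathbb R^{d-1}$. For $t\ge0$ let $W(t)=0$. Since $|\hat f(\xi)|\le\|f\|_{L^1}$, assumption (3.2) holds with

$$
w(t)=L_{1,d-1}\,\lambda^{(d+1)/2}\,\mathbf 1_{\{t<0\}} .
$$

For $u\in C_c^\infty(\Omega^-)$, the inequality $(\lambda-|\xi|^2)_+\ge\lambda-|\xi|^2$ gives

$$
q_\sigma(u)\le\int\big(|\nabla u|^2-(\lambda-\sigma^2)|u|^2\big)\,dx\,dt .
$$

Suppose that $\lambda_N<\lambda$, and choose $0<\sigma_m<(\lambda-\lambda_m)^{1/2}$ for $m\le N$. By the min–max principle, $q_{\sigma_m}$ is negative definite on an $m$-dimensional subspace of $C_c^\infty(\Omega^-)$. Proposition 3.1 and (4.1) yield

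$$
\sum_{m=1}^N\sigma_m\le\tfrac14L_{1,d-1}\,|\Omega|\,\lambda^{(d+1)/2}=L_{1/2,d}\,|\Omega|\,\lambda^{(d+1)/2}.
$$

It remains to let $\sigma_m\to(\lambda-\lambda_m)^{1/2}$. $\square$

*Proof of Theorem 1.2.* Let $\lambda>\lambda_j(D)$. Choose a $j$-dimensional subspace of $C_c^\infty(D)$ on which the Rayleigh quotient is less than $\lambda$. Its elements are supported in $\{|y|<R\}$ for some $R$.

The translates of $D$ in the $y$ direction by $0,\ell,\dots,(M-1)\ell$ are disjoint. The corresponding translates of the subspace therefore span a space of dimension $Mj$ on which the Rayleigh quotient is less than $\lambda$. This space is contained in $C_c^\infty(\Omega\times I)$, where $I$ is an interval of length $M\ell+2R$.

The Dirichlet eigenvalues of $\Omega\times I$ are $\lambda_m(\Omega)+\pi^2n^2/|I|^2$ with $m,n\ge1$. Counting those below $\lambda$ and using Theorem 1.1, we obtain

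$$
Mj\le\frac{M\ell+2R}{\pi}\sum_m\big(\lambda-\lambda_m(\Omega)\big)_+^{1/2}\le(M\ell+2R)\,L_{0,d+1}\,|\Omega|\,\lambda^{(d+1)/2}.
$$

Divide by $M$, let $M\to\infty$, and then let $\lambda\to\lambda_j(D)$. Since $|D|=\ell|\Omega|$, the theorem follows. $\square$

*Proof of Theorem 1.3.* We first prove the inequality for $\gamma=1/2$. The operator $h_B=(-i\nabla_x-A)^2$ on $L^2(\mathbb R^2)$ has eigenvalues $(2m+1)B$, $m\ge0$, whose eigenspaces span $L^2(\mathbb R^2)$. The corresponding projections have integral kernels bounded in modulus by $B/2\pi$. Hence the kernel of $(\lambda-h_B)_+$ is bounded by

$$
\frac B{2\pi}\sum_{m\ge0}\big(\lambda-(2m+1)B\big)_+\le\frac1{4\pi}\int_0^\infty(\lambda-s)_+\,ds=L_{1,2}\,\lambda^2 .
$$

The inequality holds because a convex function at the midpoint of $[2mB,(2m+2)B]$ is at most its mean over that interval.

Thus (3.2) holds for $W(t)=(\lambda-h_B)_+\mathbf 1_{\{t<0\}}$, with the same function $w$ as in the proof of Theorem 1.1. Since $(\lambda-h_B)_+\ge\lambda-h_B$ as forms, that proof applies with the magnetic form in place of the Dirichlet integral.

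Now let $0\le\gamma<1/2$ and put $\beta=\gamma+1/2<1$. We use the following result from [FLW]: for every $B>0$ and $0\le\beta<1$, there are a bounded open set $\omega\subset\mathbb R^2$ and $\lambda>0$ such that the Dirichlet eigenvalues $\mu_m$ of $h_B$ in $\omega$ satisfy

$$
\sum_m(\lambda-\mu_m)_+^\beta>L_{\beta,2}\,|\omega|\,\lambda^{\beta+1}.
$$

The set $\omega\times(0,\ell)$ is a subgraph, and the eigenvalues of $H_B$ on it are $\mu_m+\pi^2n^2/\ell^2$. By convergence of Riemann sums and (4.1),

$$
\lim_{\ell\to\infty}\frac1\ell\sum_{m,n\ge1}\Big(\lambda-\mu_m-\frac{\pi^2n^2}{\ell^2}\Big)_+^\gamma
=L_{\gamma,1}\sum_m(\lambda-\mu_m)_+^\beta
>L_{\gamma,3}\,|\omega|\,\lambda^{\gamma+3/2}.
$$

So (1.1) fails for large $\ell$. $\square$

*Proof of Theorem 1.4.* Use horospherical coordinates centred at $p$. Then $\mathbb H^d=\mathbb R^{d-1}\times\mathbb R$, with metric $dt^2+e^{-2t}|dx|^2$ and volume element $e^{-(d-1)t}\,dx\,dt$. The geodesic rays to $p$ are the half lines on which $x$ is constant and $t\to+\infty$. Hence $U=\Omega$ satisfies (3.1).

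For $v\in C_c^\infty(\Omega)$ write $v=e^{(d-1)t/2}u$. Then $\int|v|^2\,d\mathrm{vol}=\int|u|^2\,dx\,dt$, and an integration by parts gives

$$
\int|\nabla v|^2\,d\mathrm{vol}=\int\Big(|\partial_tu|^2+e^{2t}|\nabla_xu|^2+\frac{(d-1)^2}4|u|^2\Big)\,dx\,dt .
$$

Let $W(t)$ be the Fourier multiplier with symbol $(\lambda-e^{2t}|\xi|^2)_+$. This symbol is nonincreasing in $t$, and (3.2) holds with

$$
w(t)=L_{1,d-1}\,\lambda^{(d+1)/2}\,e^{-(d-1)t}.
$$

Moreover,

$$
q_\sigma(u)\le\int\Big(|\nabla v|^2-\Big(\lambda+\frac{(d-1)^2}4-\sigma^2\Big)|v|^2\Big)\,d\mathrm{vol}.
$$

As in the proof of Theorem 1.1, the min–max principle and Proposition 3.1 now give

$$
\sum_j\Big(\lambda+\frac{(d-1)^2}4-\lambda_j\Big)_+^{1/2}\le\frac14\int_\Omega w(t)\,dx\,dt=L_{1/2,d}\operatorname{vol}(\Omega)\,\lambda^{(d+1)/2}. \qquad\square
$$
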